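\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{exam}[subsubsection]{Example}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\Zip}{\mathrm{Zip}}
\newcommand{\SL}{\mathrm{SL}}
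\newcommand{\ad}{\mathrm{ad}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\bs}{\backslash}
\newcommand{\ov}{\overline}
\newcommand{\pair}[1]{\langle #1\rangle}

\title[Complete subvarieties of Shimura varieties]{Complete subvarieties and tautological rings of Shimura varieties in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the largest dimension of a complete subvariety in the special fiber of a simple non-compact Shimura variety of Hodge type, at an odd prime of good reduction. The smallest codimension is the number of vertices of a path in the Dynkin diagram, and it does not depend on the prime. We deduce this from a description of the tautological ring modulo homological equivalence. That ring is the Chow ring of the compact dual with the dual of the largest cusp removed, and the complete Ekedahl--Oort strata form a basis of its linear dual.
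\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Complete subvarieties of the moduli of abelian varieties}
Let $A_g$ be the moduli space of principally polarized abelian varieties of dimension $g$. The Chern classes $\lambda_1,\dots,\lambda_g$ of the Hodge bundle generate the \emph{tautological ring} of $A_g$. Van der Geer \cite{vdG} identified this ring with the quotient of the Chow ring of the Lagrangian Grassmannian by the relation $\lambda_g=0$. The quotient vanishes in degrees above $\dim A_g-g$, and $\lambda_1$ is ample. Hence a complete subvariety of $A_g$ has codimension at least $g$.

In characteristic $p$ this bound is attained by the locus of $p$-rank zero \cite{NO}, and that locus in turn shows that the tautological ring has no further relations. Over $\CC$ the bound is not attained for $g\ge 3$, by Keel--Sadun \cite{KS}. The correct value over $\CC$ was found by Grushevsky, Mondello, Salvati Manni and Tsimerman \cite{GMST}.

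\subsection{Other Shimura varieties}
For the reduction modulo $p$ of any non-compact Shimura variety one can ask the same two questions. How large can a complete subvariety be? Which relations hold among the Chern classes of automorphic vector bundles?

Van der Geer and Katsura \cite{vdGK} treated complete subvarieties of the moduli of K3 surfaces. Wedhorn and Ziegler \cite{WZ} computed the tautological ring of a toroidal compactification in the Hodge type case: it is the Chow ring of the compact dual. For the open variety, Cooper \cite{Coo} computed the ring of a Hilbert modular variety and asked for a general description. The method used for $A_g$ does not extend directly. For a unitary group, for instance, the top Chern class of the Hodge bundle vanishes already on the compact dual, so it gives no new relation.

In this paper we answer the first question, and we answer the second one modulo homological equivalence.

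\subsection{Main results}
Let $(G,X)$ be a Shimura datum of Hodge type such that $G^{\ad}$ is simple and isotropic over $\Q$. Let $p>2$ be a prime, and fix a level which is hyperspecial at $p$ and sufficiently small away from $p$. Let $S$ be the special fiber, over $k=\ov\F_p$, of the integral canonical model, and put $d=\dim S$.

\subsubsection{Complete subvarieties}
Let $\Delta$ be the Dynkin diagram of $G_{\CC}$. The Hodge cocharacter marks one \emph{special} vertex in each component of $\Delta$. Let $F$ be a proper rational boundary component of maximal dimension. Its stabilizer $P$ is a maximal parabolic subgroup of $G$ over $\Q$. Let $\Delta_P\subset\Delta$ be the set of vertices which do not belong to the Levi quotient of $P$.

\begin{theorem}\label{th:dim}
Let $c$ be the least number of vertices of a path in $\Delta$ which starts at a special vertex and ends in $\Delta_P$. Then the largest dimension of a complete subvariety of $S$ is $d-c$. It is attained by the closure of an Ekedahl--Oort stratum.
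\end{theorem}

\begin{exam}
The table gives $c$ for the usual isotropic groups over a totally real field. The vertices in each component are numbered as in Bourbaki.
\begin{center}
\begin{tabular}{lcc}
group & $\Delta_P$ & $c$\\ \hline
symplectic of rank $n$, split & $\{1\}$ & $n$\\
symplectic of rank $n\ge2$, quaternionic & $\{2\}$ & $n-1$\\
unitary of absolute rank $n-1$, over a division algebra & $\{r,n-r\}$ & $\min_\tau b_\tau-r+1$\\
\quad of degree $r$, with signatures $(a_\tau,b_\tau)$, $a_\tau\ge b_\tau$ & & \\
$\mathrm{SO}(n,2)$ of Witt index two, $n\ge5$ & $\{2\}$ & $2$\\
$\mathrm{SO}^*(2n)$, $n\ge5$ & $\{2\}$ & $n-2$
\end{tabular}
\end{center}
For $\mathrm{GU}(a,b)$ attached to an imaginary quadratic field, with $a\ge b$, the largest dimension is thus $(a-1)b$, whether $p$ is split or inert. General linear sections of the minimal compactification reach only $a+b-2$.
\end{exam}

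\subsubsection{The tautological ring}
Let $X^\vee$ be the compact dual of $X$, and let $F^\vee\subset X^\vee$ be the Zariski closure of $F$. Put $R=\CH^*(X^\vee)$; all Chow groups have rational coefficients. Chern classes of automorphic vector bundles define a graded homomorphism
\begin{equation*}
\rho: R\to \CH^*(S),
\end{equation*}
whose image is the tautological ring. We call an Ekedahl--Oort stratum \emph{complete} if its closure in $S$ is proper. Fix a prime $\ell\neq p$.

\begin{theorem}\label{th:ring}
For $\alpha\in R^j$ the following are equivalent.
\begin{enumerate}
\item The restriction of $\alpha$ to $X^\vee\setminus F^\vee$ is zero.
\item The class of $\rho(\alpha)$ in $\rH^{2j}(S,\Q_\ell(j))$ is zero.
\item The degree of $\rho(\alpha)$ is zero on every complete subvariety of $S$ of dimension $j$.
\end{enumerate}
Moreover, the degrees on the closures of the complete Ekedahl--Oort strata of dimension $j$ form a basis of the linear dual of $\CH^j(X^\vee\setminus F^\vee)$.
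\end{theorem}

\subsubsection{Rational equivalence}
Cooper's question concerns the kernel of $\rho$ itself. Here we obtain one inclusion in general, and equality in two cases.

\begin{cor}\label{c:chow}
The kernel of $\rho$ is contained in the kernel of $R\to\CH^*(X^\vee\setminus F^\vee)$. The two are equal if $\dim F=0$, and for Hilbert--Siegel modular varieties.
\end{cor}

We do not prove equality in the remaining cases. It would follow from the conjecture that rational and homological equivalence agree on smooth projective varieties over finite fields, together with the Tate conjecture.

\subsection{The method, and prior results}
There are two steps. In \S\ref{s:relations} we show over $\CC$ that classes supported on $F^\vee$ vanish in the cohomology of the Shimura variety. This step is not new in substance. Franke \cite{Fra} determined which invariant forms on a congruence quotient are exact, and the equivalence of (1) and (2) can be extracted from his work. We give a short direct proof of the implication that we need, by averaging over Hecke translates in the manner of Venkataramana \cite{Ven}.

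The new step is to show that every other tautological class is detected by a complete subvariety. In \S\ref{s:complete} we bound from below the $p$-ranks of a degenerating family, as in the classical argument for $A_g$. We then show that these bounds force a Hodge--Newton decomposition. This limits the number of Ekedahl--Oort strata which are not complete. In \S\ref{s:proofs} we compare that number with the number of relations, and the two agree. The proof does not require the class of any individual stratum.

\section{Notation}

\subsection{Root data}
We fix an isomorphism $\ov\Q_p\cong\CC$ compatible with the chosen prime of the reflex field. We write $G$ also for the reductive model over $\Z_p$, and fix a Borel pair $T\subset B$ over $\Z_p$, with Weyl group $W$. We identify $\Delta$ with the set of simple roots. For $I\subset\Delta$, let $M_I$ be the standard Levi subgroup with simple roots $I$, and $W_I$ its Weyl group. Let $\cO$ be the ring of Witt vectors of $k$, and $\sigma$ its Frobenius.

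Let $V$ be a symplectic representation giving a Hodge embedding. Let $\mu$ be the dominant Hodge cocharacter, normalized to have weights $0$ and $1$ on $V$. Let $W_\mu$ be its stabilizer in $W$, and $\ov\mu$ the average of its $\sigma$-conjugates. Since $G^{\ad}$ is simple and isotropic over $\Q$, it has no compact factor over $\RR$. Thus $\mu$ is non-trivial on every simple factor.

The Schubert cells of $X^\vee$ are indexed by the shortest representatives of the cosets in $W/W_\mu$. The classes of their closures form a basis of $R$.

\subsection{Integral models}\label{ss:models}
Let $\sS$ be the integral canonical model \cite{Kis}. It is smooth, and finite over a Siegel moduli scheme. It carries an abelian scheme $\cA$, on which $\mathrm{End}_G(V)$ acts up to isogeny. The Hodge line bundle is ample and automorphic. We use the following known results.

\subsubsection{Compactification}\label{sss:tor}
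By \cite[Theorems 1 and 4.1.5]{MP}, $\sS$ has a smooth proper toroidal compactification whose boundary is a relative normal crossings divisor. The boundary strata are flat over $\Z_{(p)}$. The abelian scheme extends to a semi-abelian scheme whose toric rank is constant on each stratum. In particular, specialization identifies the $\ell$-adic cohomology of $S$ with that of $\sS_{\CC}$.

\subsubsection{Dieudonn\'e modules}
The Dieudonn\'e module at $x\in S(k)$, with its tensors, gives an element $b_x\in G(\cO)\mu(p)G(\cO)$, well defined up to $\sigma$-conjugation by $G(\cO)$ \cite{Kis,Wor}.\footnote{Other conventions replace $\mu$ by $\sigma\mu$, or replace $(V,\mu)$ by $(V^*,-w_0\mu)$. This makes no difference below, since the cocharacter $h_P$ of \S\ref{ss:triples} is fixed by $\sigma$ and by $-w_0$.} Let $\nu_x$ be its dominant Newton cocharacter. The weights of $\nu_x$ on $V$ are the slopes of $\cA_x$, so they lie in $[0,1]$. Mazur's inequality \cite{RR} states that
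\begin{equation}\label{eq:mazur}
\ov\mu-\nu_x=\sum_{\alpha\in\Delta}c_\alpha(x)\,\alpha^\vee,\qquad c_\alpha(x)\ge0.
\end{equation}

\subsubsection{Zips}\label{sss:zips}
Let $\Zip_G$ be the stack over $k$ of $G$-zips of type $\mu$. It is a smooth quotient stack with $|W/W_\mu|$ points. It has a unique closed point, of codimension $d$. The reduced stabilizer of each point is an extension of a finite group by a unipotent group \cite{PWZ}.

The points of $\Zip_G$ correspond to the classes in $G(\cO)\mu(p)G(\cO)$ modulo $\sigma$-conjugation by $G(\cO)$ and multiplication on either side by the kernel of $G(\cO)\to G(k)$ \cite{Vie,Wor}. The same holds for a standard Levi subgroup $M$ over $\Z_p$, and we obtain a map $|\Zip_M|\to|\Zip_G|$.

By \cite{Bro} (see also \cite{WZ}) we have $\CH^*(\Zip_G)=R$, and the closures of the points give a basis. There is a smooth \cite{Zha} and surjective \cite{Nie,KMS} morphism
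\begin{equation*}
\zeta:S\to\Zip_G
\end{equation*}
which sends $x$ to the class of $b_x$. Its fibers are the Ekedahl--Oort strata, and $\rho=\zeta^*$ \cite{WZ}.

\section{Relations coming from the cusps}\label{s:relations}

In this section $P$ is any maximal proper parabolic subgroup of $G$ over $\Q$. We fix a connected component $X^+$ of $X$, and write $F_P$ for the boundary component of $X^+$ stabilized by $P$.

\subsection{The subgroup attached to a cusp}\label{ss:triples}
We recall the following from \cite[Chapter III, \S\S3--4]{AMRT}. There are a real $\mathfrak{sl}_2$-triple $(e,h,f)$ in $\mathfrak g^{\der}$ and a point $x_0\in X^+$ such that:
\begin{itemize}
\item $P$ is the parabolic subgroup defined by $h$;
\item the Hodge cocharacter of $x_0$ is $\mu'+h'/2$, where $\mu'$ centralizes the triple and $h'$ is conjugate to $h$ under $\SL_2(\CC)$;
\item the $\SL_2(\RR)$-orbit of $x_0$ is an upper half plane $\HH$, and $F_P$ is the orbit of its cusp $\infty$ under the identity component of the real centralizer of $h$.
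\end{itemize}
We may take the triple to be rational. Indeed, after conjugation by the unipotent radical of $P(\RR)$, the element $h$ is rational. The orbit of $e$ under the connected real centralizer of $h$ is open in the weight two space of $h$. So we can make $e$ rational as well, and then $f$ is rational.

Let $H$ be the derived group of the connected centralizer of the triple. It is defined over $\Q$. The orbit of $x_0$ under $\SL_2(\RR)\times H(\RR)^+$ is a Hermitian symmetric subdomain $\HH\times D$ of $X^+$. Its compact dual is a subvariety $\PP^1\times D^\vee$ of $X^\vee$.

Let $h_P$ be the dominant cocharacter of $T$ conjugate to $h$. It is fixed by $\sigma$ and by $-w_0$. Its centralizer is $M_P:=M_{\Delta\setminus\Delta_P}$; let $W_P$ be the Weyl group of $M_P$. Let $Y_P\subset X^\vee$ be the Schubert variety formed by the cells indexed by $W_P/(W_P\cap W_\mu)$.

\begin{lemma}\label{l:cusp}
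\begin{enumerate}
\item The weights of $h_P$ on $V$ lie in $\{-1,0,1\}$. The cocharacter $\mu$ has weight $1$ where $h_P$ has weight $1$, and weight $0$ where $h_P$ has weight $-1$.
\item The Zariski closure $F_P^\vee$ of $F_P$ is $\{\infty\}\times D^\vee$. It is a translate of $Y_P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\mu_1=\mu'+h/2$. It is conjugate to $\mu$, and $f$ lowers its weights by one. Its weights on $\mathfrak g$ are $-1,0,1$. Since $f$ is injective on the positive weight spaces of $h$, the weights of $\mu_1$ on these spaces are non-negative. Order the roots lexicographically, first by $h$ and then by $\mu_1$. Both cocharacters are then dominant, so the pair $(h,\mu_1)$ is conjugate to $(h_P,\mu)$.

Since $\mu_1$ has only two weights on $V$, the irreducible $\SL_2$-constituents of $V$ have dimension at most two. This gives (1).

Let $M$ be the centralizer of $h$. An element of $\mathrm{Lie}(M)$ of $\mu_1$-weight $\pm1$ is killed by $e$ or by $f$. It has $h$-weight zero, so it commutes with the triple and lies in $\mathrm{Lie}(H)$. Therefore $M(\CC)$ and $H(\CC)$ have the same closed orbit through the point of $X^\vee$ defined by $\mu_1$. This orbit is a translate of $Y_P$. The same holds at the other fixed point of $h$ on $\PP^1$, and $\infty$ is one of these two points. This gives (2).
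\end{proof}

\subsection{The vanishing statement}
Let $I_P\subset R$ be the image of $\CH_*(F_P^\vee)$. By Lemma \ref{l:cusp}, it has a basis given by the Schubert cells in $Y_P$. Thus
\begin{equation}\label{eq:dimI}
R/I_P=\CH^*(X^\vee\setminus F_P^\vee),\qquad \dim I_P=|W_P/(W_P\cap W_\mu)|.
\end{equation}

\begin{prop}\label{p:vanish}
For $\alpha\in I_P$, the class of $\rho(\alpha)$ in the $\ell$-adic cohomology of $S$ is zero.
\end{prop}

By \S\ref{sss:tor}, it is enough to prove this on each component $\Gamma\bs X^+$ of $\sS(\CC)$. We identify $R_{\CC}$ with the algebra of invariant differential forms on $X^+$. Up to a sign depending on the degree, the form $\alpha$ represents the corresponding polynomial in Chern classes. For a square integrable form $z$ on $\Gamma\bs X^+$, let $\ov z$ be its orthogonal projection to the invariant forms.

\begin{lemma}\label{l:average}
Let $z$ be a smooth closed form with compact support on $\Gamma\bs X^+$. Then $\ov z$ is the pointwise limit of a uniformly bounded sequence of smooth closed forms with compact support.
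\end{lemma}

\begin{proof}
For $g\in G^{\ad}(\Q)^+$, let $T_gz$ be the mean of the finitely many forms $\gamma^*z$, where $\gamma\in\Gamma\bs\Gamma g\Gamma$. The operator $T_g$ preserves closedness, compactness of support, and inner products with invariant forms. It does not increase the $L^2$-norm, nor the sup norm of a form or of its covariant derivative.

Let $\mathcal K$ be the convex hull of the orbit of $z$ under the monoid generated by the $T_g$. The $L^2$-closure of $\mathcal K$ has a unique element $z_\infty$ of least norm, so $T_gz_\infty=z_\infty$ for all $g$. On a common finite cover, the forms $\gamma^*z_\infty$ have the same norm as their mean $z_\infty$. By strict convexity, they all equal $z_\infty$. Since $G^{\ad}(\Q)^+$ is dense in $G^{\ad}(\RR)^+$, the form $z_\infty$ is invariant. Hence $z_\infty=\ov z$.

Choose $z_n\in\mathcal K$ converging to $\ov z$ in $L^2$. The $z_n$ are uniformly bounded and equicontinuous, so they converge pointwise.
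\end{proof}

\begin{proof}[Proof of Proposition \ref{p:vanish}]
Let $z$ be a closed form with compact support. We claim that the class $\ov z\in R_\CC$ restricts to zero on $\{\infty\}\times D^\vee$.

Choose neat arithmetic subgroups $\Gamma_1\subset\SL_2(\Q)$ and $\Gamma_2\subset H(\Q)^+$ which map into $\Gamma$. The manifold
\begin{equation*}
Z=(\Gamma_1\bs\HH)\times(\Gamma_2\bs D)
\end{equation*}
has finite volume. It maps properly to $\Gamma\bs X^+$, because it comes from a semisimple subgroup defined over $\Q$. Let $\theta$ be the area form of $\HH$, and let $\beta$ be an invariant form on $D$. The surface $\Gamma_1\bs\HH$ is not compact, so $\theta$ is exact on it. For $z_n$ as in Lemma \ref{l:average}, Stokes' theorem gives $\int_Z z_n\wedge\theta\wedge\beta=0$. By dominated convergence, $\int_Z\ov z\wedge\theta\wedge\beta=0$.

The last integrand is invariant, so its component of top degree is zero. Passing to compact duals, we find that the restriction of $\ov z$ to $\{\infty\}\times D^\vee$ is orthogonal to every class $\beta$. The claim follows by Poincar\'e duality.

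Now let $\alpha\in I_P$ have degree complementary to that of $z$. By the claim and the projection formula, $\ov z\cdot\alpha=0$ in $R_\CC$. Therefore
\begin{equation*}
\int_{\Gamma\bs X^+}z\wedge\alpha=\int_{\Gamma\bs X^+}\ov z\wedge\alpha=0.
\end{equation*}
This holds for every $z$, so $\alpha$ is exact on $\Gamma\bs X^+$.
\end{proof}

\section{A complete locus in the special fiber}\label{s:complete}

In this section we construct a proper closed subset $C\subset S$, and we show that few Ekedahl--Oort strata meet its complement.

\subsection{Degenerations and $p$-ranks}
Choose an isotypic component $V_1$ of $V$ over $\Q$ on which $G^{\der}$ acts non-trivially. The center $E$ of $\mathrm{End}_G(V_1)$ is a number field, and
\begin{equation*}
V_1\otimes\CC=\bigoplus_{\iota:E\to\CC}U_\iota^{\oplus m}
\end{equation*}
with $U_\iota$ irreducible. For $P$ as in \S\ref{s:relations}, let $t_P\ge1$ be the multiplicity of the weight $1$ of $h_P$ on $U_\iota$. It is independent of $\iota$, because $h$ is rational and commutes with $E$. It is also the multiplicity of the weight $-1$. We fix $P_0$ such that $t:=t_{P_0}$ is as small as possible, and put $h_0=h_{P_0}$.

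For a prime $\mathfrak q\mid p$ of $E$, consider the summand of the $F$-isocrystal of $\cA$ which corresponds to $V_1\otimes_EE_{\mathfrak q}$. For a point $x$ of $S$ and $i\in\{0,1\}$, let $f^i_{\mathfrak q}(x)$ be the multiplicity of the slope $i$ in this summand, divided by $m[E_{\mathfrak q}:\Q_p]$. If $x\in S(k)$ and $\iota$ induces $\mathfrak q$, this is the multiplicity of the weight $i$ of $\nu_x$ on $U_\iota$.

\begin{defn}
Let $C\subset S$ be the set of points $x$ such that $f^i_{\mathfrak q}(x)<t$ for some $\mathfrak q$ and some $i$.
\end{defn}

The set $C$ is closed, by Grothendieck's specialization theorem.

\begin{prop}\label{p:proper}
The reduced subscheme $C$ is proper over $k$.
\end{prop}

\begin{proof}
Otherwise there is a $k[[u]]$-point of the toroidal compactification whose generic point $x$ lies in $C$ and whose closed point $y$ lies on the boundary. By \S\ref{sss:tor}, the point $y$ is the specialization of a point of characteristic zero in the same stratum. At such a point, the rational first homology of the toric part is the subspace of $V$ on which $h$ has weight $1$, for the triple attached to some $P$.

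Endomorphisms of $\cA$ extend to the semi-abelian scheme \cite[I.2.7]{FC}. They act on the character lattice of the torus, which is locally constant along the stratum. Therefore the isogeny factor of $\cA_x$ corresponding to $V_1$ has toric rank $mt_P[E:\Q]$.

By Raynaud's uniformization \cite[Chapters II--III]{FC}, the $p$-divisible group of this factor has a multiplicative subgroup $\Lambda\otimes\mu_{p^\infty}$ and an \'etale quotient $\Lambda'\otimes\Q_p/\Z_p$. Here $\Lambda$ and $\Lambda'$ are lattices of that rank. By functoriality, $\Lambda_\Q$ and $\Lambda'_\Q$ are $E$-vector spaces, of dimension $mt_P$. Hence $f^i_{\mathfrak q}(x)\ge t_P\ge t$ for all $\mathfrak q$ and $i$. This contradicts $x\in C$.
\end{proof}

\subsection{Newton points outside $C$}

\begin{prop}\label{p:touch}
Let $x\in S(k)\setminus C$. Then $c_\alpha(x)=0$ for all $\alpha\in\Delta_{P_0}$.
\end{prop}

We first record some facts about the weights of $U=U_\iota$.

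\subsubsection{Extreme weights}
The cocharacter $\mu$ has only two weights on $U$, and it is non-trivial on every simple factor. So exactly one simple factor acts non-trivially on $U$. Let $r$ be its special vertex. By \cite[1.3.9]{Del}, $U$ is the minuscule representation of this factor attached to a vertex $s$ in the following list.
\begin{center}
\begin{tabular}{ll}
$A_{n-1}$ & $r\in\{1,n-1\}$ or $s\in\{1,n-1\}$;\\
$B_n$ & $r=1$, $s=n$;\\
$C_n$ & $r=n$, $s=1$;\\
$D_n$ & $r\in\{n-1,n\}$, $s=1$; or $r=1$, $s\in\{n-1,n\}$.
\end{tabular}
\end{center}
For $D_4$ the list is to be read up to triality. Let $s^*$ be the vertex attached to the dual of $U$.

For a dominant rational cocharacter $\eta$, let $\Sigma^+(\eta)$ and $\Sigma^-(\eta)$ be the sets of weights of $U$ on which $\eta$ is maximal and minimal. Let $J^+(\eta)$ be the connected component containing $s$ of the set of vertices orthogonal to $\eta$; it is empty if $s$ is not such a vertex. Define $J^-(\eta)$ in the same way using $s^*$. Then $\Sigma^+(\eta)$ is the orbit of the highest weight under $W_{J^+(\eta)}$, and $\Sigma^-(\eta)$ is the orbit of the lowest weight under $W_{J^-(\eta)}$. Thus $\Sigma^\pm(\eta)\subset\Sigma^\pm(\eta')$ if and only if $J^\pm(\eta)\subset J^\pm(\eta')$.

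\begin{lemma}\label{l:faces}
Let $x\in S(k)\setminus C$ and $\nu=\nu_x$. Then $\Sigma^\pm(h_0)\subset\Sigma^\pm(\nu)$.
\end{lemma}

\begin{proof}
Since $x\notin C$, the cocharacter $\nu$ takes the value $1$ on $\Sigma^+(\nu)$ and $0$ on $\Sigma^-(\nu)$, and
\begin{equation}\label{eq:size}
|\Sigma^\pm(\nu)|\ge t=|\Sigma^\pm(h_0)|.
\end{equation}
By Lemma \ref{l:cusp}, $\Sigma^\pm(h_0)\subset\Sigma^\pm(\mu)$. We also have $\Sigma^\pm(\nu)\subset\Sigma^\pm(\mu)$. Indeed, the sum $\xi$ of the elements of $\Sigma^+(\nu)$ is a dominant weight, so \eqref{eq:mazur} gives $|\Sigma^+(\nu)|=\pair{\xi,\nu}\le\pair{\xi,\ov\mu}$. Every $\sigma$-conjugate of $\mu$ has weights $0$ and $1$ on $U$, so each of them must equal $1$ on all of $\Sigma^+(\nu)$. For $\Sigma^-(\nu)$ the sum is anti-dominant, and the argument is the same.

Thus $J^\pm(h_0)$ and $J^\pm(\nu)$ both lie in $J^\pm(\mu)$. There are three cases.

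\emph{Case 1: $J^+(\mu)$ is empty or a chain ending at $s$, and likewise for $J^-(\mu)$ and $s^*$.} The connected subdiagrams of a chain which contain a given end are totally ordered by inclusion. So the lemma follows from \eqref{eq:size}. This covers the whole list, except for the two cases below.

\emph{Case 2: type $D_n$ with $n\ge5$ and $r=1$.} The element $e$ raises Hodge weights by one, so it has rank at most two on the orthogonal representation. Hence $h_0$ is $(2,0,\dots,0)$ or $(1,1,0,\dots,0)$. In the first case $\Sigma^\pm(h_0)=\Sigma^\pm(\mu)$, and \eqref{eq:size} suffices.

In the second case $J^\pm(h_0)=\{3,\dots,n\}$ and $t=2^{n-3}$. If $J^+(\nu)$ contains both $n-1$ and $n$, then it is $\{j,\dots,n\}$ with $2^{n-j}\ge t$. So $j\le 3$, and we are done. If not, $J^+(\nu)$ is a chain of at most $n-2$ vertices, so $|\Sigma^+(\nu)|\le n-1$. By \eqref{eq:size}, we must have $n=5$ and $3\in J^+(\nu)$. But then $s^*$ is the other spin vertex, and it is orthogonal to $\nu$ because $|\Sigma^-(\nu)|>1$. So $s^*\in J^+(\nu)$, a contradiction.

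\emph{Case 3: type $A_{n-1}$ with $2\le s\le n-2$.} By symmetry we may take $r=1$. Then $e$ has rank one on the standard representation, so $h_0=(1,0,\dots,0,-1)$. Hence $J^\pm(h_0)=\{2,\dots,n-2\}$ and $t=\binom{n-2}{s-1}$.

Suppose that some vertex of $\{2,\dots,n-2\}$ is not orthogonal to $\nu$. By \eqref{eq:size}, neither of the intervals $J^\pm(\nu)$ is a proper subset of $\{2,\dots,n-2\}$. So both contain $n-1$, and both lie in $\{3,\dots,n-1\}$. Then
\begin{equation*}
|\Sigma^+(\nu)|\cdot|\Sigma^-(\nu)|\le\binom{n-2}{s-2}\binom{n-2}{s}<t^2,
\end{equation*}
contradicting \eqref{eq:size}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:touch}]
Define a bilinear form on rational cocharacters by
\begin{equation*}
Q(\eta,\eta')=\sum_\iota\sum_\chi\pair{\chi,\eta}\pair{\chi,\eta'},
\end{equation*}
where $\chi$ runs over the weights of $U_\iota$. It is invariant under $W$ and $\sigma$. By Lemmas \ref{l:cusp} and \ref{l:faces},
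\begin{equation*}
Q(h_0,\nu_x)=t[E:\Q]=Q(h_0,\mu)=Q(h_0,\ov\mu).
\end{equation*}
Invariance under $W$ gives $2Q(h_0,\alpha^\vee)=Q(\alpha^\vee,\alpha^\vee)\pair{\alpha,h_0}$. So \eqref{eq:mazur} implies
\begin{equation*}
\sum_{\alpha\in\Delta}c_\alpha(x)\,Q(\alpha^\vee,\alpha^\vee)\pair{\alpha,h_0}=0.
\end{equation*}
Every simple factor acts non-trivially on $V_1$, so $Q(\alpha^\vee,\alpha^\vee)>0$. All the terms are therefore non-negative, and $\pair{\alpha,h_0}>0$ for $\alpha\in\Delta_{P_0}$.
\end{proof}

\subsection{Reduction to a Levi subgroup}
We use the Hodge--Newton decomposition in the following form (\cite{Kot}; see \cite[\S2.5]{CKV}). Let $b\in G(\cO)\mu(p)G(\cO)$ have dominant Newton cocharacter $\nu$. Let $M'$ be a standard Levi subgroup over $\Z_p$ which contains the centralizer of $\nu$, and whose coroots span a space containing $\ov\mu-\nu$. Then $b$ is $\sigma$-conjugate under $G(\cO)$ to an element of $M'(\cO)\mu(p)M'(\cO)$, hence to an element of $M'(\cO)\mu(p)$.

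\begin{prop}\label{p:levi}
For $x\in S(k)\setminus C$, the point $\zeta(x)$ lies in the image of $|\Zip_{M_{P_0}}|\to|\Zip_G|$.
\end{prop}

\begin{proof}
Let $I=\{\alpha\in\Delta: c_\alpha(x)>0\}$ and $I'=\{\alpha\in\Delta\setminus I:\pair{\alpha,\nu_x}=0\}$. Both sets are stable under $\sigma$. For $\alpha\notin I$ we have
\begin{equation*}
\pair{\alpha,\nu_x}=\pair{\alpha,\ov\mu}+\sum_{\beta\in I}c_\beta(x)\,|\pair{\alpha,\beta^\vee}|.
\end{equation*}
So the roots in $I'$ are orthogonal to $\mu$ and to $I$.

The Hodge--Newton decomposition applies to $M'=M_{I\cup I'}$, so we may assume that $b_x\in M'(\cO)\mu(p)$. Let $N$ be the normal semisimple subgroup of $M'$ with simple roots $I'$. Then $M'(\cO)=N(\cO)M_I(\cO)$. Write $b_x=nb'$ with $n\in N(\cO)$ and $b'\in M_I(\cO)\mu(p)$.

Since $\mu(p)$ centralizes $N$, conjugation by $b'$ is an automorphism of $N$ over $\cO$. Lang's theorem and successive approximation give $u\in N(\cO)$ with $u^{-1}nb'\sigma(u)b'^{-1}=1$. Thus $b_x$ is $\sigma$-conjugate to $b'$. Finally, $M_I\subset M_{P_0}$ by Proposition \ref{p:touch}.
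\end{proof}

\begin{cor}\label{c:count}
At least $\dim R-\dim I_{P_0}$ Ekedahl--Oort strata are complete.
\end{cor}

\begin{proof}
There are $\dim R$ strata. By \S\ref{sss:zips} and \eqref{eq:dimI}, the stack $\Zip_{M_{P_0}}$ has $\dim I_{P_0}$ points. By Proposition \ref{p:levi}, every stratum which does not come from one of these points is contained in $C$. It is then complete, by Proposition \ref{p:proper}.
\end{proof}

\section{Degrees on complete strata}\label{s:proofs}

\subsection{Linear independence}
For $w\in|\Zip_G|$, let $\mathcal Z_w$ be the reduced closure of $w$. Since $\zeta$ is smooth, $\ov S_w:=\zeta^{-1}(\mathcal Z_w)$ is the closure of the stratum $\zeta^{-1}(w)$. If this stratum is complete, we define
\begin{equation*}
\delta_w:R\to\Q,\qquad \delta_w(\alpha)=\int_{\ov S_w}\rho(\alpha).
\end{equation*}

\begin{lemma}\label{l:independent}
The functionals $\delta_w$ of the complete strata are linearly independent.
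\end{lemma}

\begin{proof}
Let $o$ be the closed point of $\Zip_G$. Then $\ov S_o$ is a reduced finite scheme; let $n_o>0$ be its degree. The class $[\mathcal Z_o]$ spans $R^d$. We normalize the Poincar\'e pairing on $R$ by giving this class degree one.

By the structure of the stabilizers, the rational Chow group of each orbit in $\Zip_G$ is spanned by its fundamental class. By the localization sequence, the Chow group of $\mathcal Z_w$ is spanned by the orbit closures that it contains. So for $\alpha\in R$ of degree $\dim\ov S_w$, we have $\alpha\cap[\mathcal Z_w]=a[\mathcal Z_o]$ on $\mathcal Z_w$, for some $a\in\Q$.

Pushing this identity forward to $\Zip_G$ gives $a=\pair{\alpha,[\mathcal Z_w]}$. Pulling it back to the proper scheme $\ov S_w$ gives $\delta_w(\alpha)=an_o$. Therefore $\delta_w=n_o\pair{-,[\mathcal Z_w]}$. The pairing is perfect and the classes $[\mathcal Z_w]$ are linearly independent, so the lemma follows.
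\end{proof}

\subsection{Proof of Theorem \ref{th:ring}}
Let $K_{\mathrm{hom}}$ and $K_{\mathrm{num}}$ be the graded subspaces of $R$ defined by conditions (2) and (3). Let $K_{\mathrm{EO}}$ be the common kernel of the $\delta_w$. By Proposition \ref{p:vanish}, for every $P$ we have
\begin{equation}\label{eq:chain}
I_P\subset K_{\mathrm{hom}}\subset K_{\mathrm{num}}\subset K_{\mathrm{EO}}.
\end{equation}
By Corollary \ref{c:count} and Lemma \ref{l:independent}, $\dim K_{\mathrm{EO}}\le\dim I_{P_0}$. So for $P=P_0$ all the inclusions in \eqref{eq:chain} are equalities, and the $\delta_w$ form a basis of the dual of $R/I_{P_0}$.

For general $P$, \eqref{eq:chain} now reads $I_P\subset I_{P_0}$, that is, $Y_P\subset Y_{P_0}$. If $F_P$ has maximal dimension, then these two irreducible varieties are equal. Hence $I_P=I_{P_0}$, and \eqref{eq:dimI} completes the proof. \qed

\subsection{Proof of Theorem \ref{th:dim}}
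From now on $P$ is the stabilizer of $F$. A basis of $R/I_P$ is given by the Schubert cells outside $Y_P$. We claim that the smallest dimension of such a cell is $c$.

Let $v\in W$ be the shortest element of its coset $vW_\mu$. Every right descent of $v$ is a special vertex. So every connected component of the support of $v$ contains a special vertex. If the cell of $v$ is not in $Y_P$, then the support of $v$ meets $\Delta_P$. The support therefore contains a path as in the theorem, and $v$ has length at least $c$.

Conversely, let $\alpha_1,\dots,\alpha_c$ be a shortest such path, with $\alpha_1$ special. The element $s_{\alpha_c}\cdots s_{\alpha_1}$ has only one reduced expression, so its only right descent is $\alpha_1$. It indexes a cell of dimension $c$ outside $Y_P$. This proves the claim.

The top non-zero degree of $R/I_P$ is therefore $d-c$. On a complete subvariety of dimension $j$, the $j$-th power of the Hodge class has positive degree. So $j\le d-c$ by Theorem \ref{th:ring}. By the last assertion of that theorem, there is a complete Ekedahl--Oort stratum of dimension $d-c$. \qed

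\subsection{Proof of Corollary \ref{c:chow}}
We have $\ker\rho\subset K_{\mathrm{hom}}=I_P$, which is the first assertion.

Suppose that $\dim F=0$, so that $I_P=R^d$. By Theorem \ref{th:dim}, no component of $S$ is proper. So every closed point of $S$ lies on an irreducible curve, closed in $S$, which is not proper. Over $\ov\F_p$, the Picard group of the normalization of such a curve is torsion. Hence $\CH_0(S)=0$, and $\rho(I_P)=0$.

Suppose that $S$ is a Hilbert--Siegel variety. Then $X^\vee$ is a product of Lagrangian Grassmannians. The subvariety $F^\vee$ consists of the tuples of Lagrangians which contain a given non-zero vector in each factor. Its class is, up to sign, the top Chern class of the Hodge bundle. The restriction $R\to\CH^*(F^\vee)$ is surjective, so this class generates the ideal $I_P$. It vanishes in $\CH^*(S)$ by \cite{vdG}. \qed

\end{document}
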